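\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bQ{\mathbb Q}
\def\bcp{\mathbb C\mathbb P}
\def\kt{\mathfrak t}
\def\del{\partial}
\def\bi{\mathbf i}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title{Toric aspects of isospectral deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a K\"ahler metric can be deformed without changing the spectrum of its Laplacian on functions. We prove that real-analytic toric K\"ahler metrics admit no non-trivial isospectral deformation through such metrics. This holds in every dimension, with no genericity assumption, and with the moment polytope free to vary. In complex dimension one analyticity is not needed: every smooth sphere of revolution is spectrally rigid among spheres of revolution. Rigidity fails when the torus is smaller. In every complex dimension $n\geq4$ we construct continuous families of isospectral, non-isometric projective manifolds with K\"ahler metrics of constant scalar curvature.
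\end{abstract}
\maketitle

\section{Introduction}

Toric K\"ahler manifolds are natural test cases for inverse spectral problems. Each of them is encoded by a convex function on a polytope, and one would like to know how much of these data the Laplace spectrum retains. Abreu \cite{Ab} asked whether one can hear the polytope. Dryden--Guillemin--Sena-Dias \cite{DGS1,DGS2} recovered generic polytopes, up to two choices, from the \emph{equivariant} spectrum, in which each eigenvalue is labelled by the weights of the torus on its eigenspace. From the ordinary spectrum, Legendre and Sena-Dias \cite{LS} recognized the Fubini--Study metric among integral toric K\"ahler manifolds. Liu and Xu \cite{LX} have recently done so among all K\"ahler manifolds. These last two results depend on very special features of the Fubini--Study metric.

For an arbitrary metric, the first question is that of spectral rigidity in the sense of Guillemin--Kazhdan \cite{GK}: is every isospectral deformation trivial? Symmetry does not seem to help here, since torus actions are the main source of non-trivial isospectral deformations \cite{GW,Go}. Our main result says that there are none in analytic toric K\"ahler geometry.

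Throughout, \emph{isospectral} means that the Laplacians on functions have the same eigenvalues with multiplicities. No equivariant information is assumed.

\begin{theorem}\label{thm:toric}
Let $M^{2n}$ be a closed connected manifold with an effective action of a torus $T$ of dimension $n$. Let $\mathcal I$ be a set of mutually isospectral toric K\"ahler structures $(g,J)$ on $(M,T)$, connected in the $C^\infty$ topology.
\begin{enumerate}
\item At each fixed point of $T$, all members of $\mathcal I$ have the same Taylor series in holomorphic normal coordinates.
\item Any two real-analytic members of $\mathcal I$ are related by an equivariant holomorphic isometry. In particular their moment polytopes agree up to translation.
\end{enumerate}
\end{theorem}

The K\"ahler class may vary in $\mathcal I$, and the polytope may have parallel faces. Nothing is assumed about the geodesic flow or the multiplicities. Part (2) applies to all extremal toric metrics, K\"ahler--Einstein ones included, because they are analytic by elliptic regularity. It also applies to the canonical metrics of Guillemin \cite{Gu}. For these we obtain a local answer to the version of Abreu's question which uses the full spectrum.

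\begin{corollary}\label{cor:local}
Let $(g_s,J_s)$ be toric K\"ahler structures on $(M,T)$, where $s$ lies in an open set $U\subset\bR^N$, and suppose that they are real-analytic on $U\times M$. Each $s_0\in U$ has a neighbourhood in which $g_s$ is isospectral to $g_{s_0}$ only if it is equivariantly and holomorphically isometric to it.

In particular, among nearby polytopes with the same normals, every Delzant polytope is determined up to translation by the spectrum of its Guillemin metric.
\end{corollary}

For $n=1$ we are dealing with spheres of revolution. Br\"uning--Heintze \cite{BH} proved spectral determination within the mirror symmetric class. Zelditch \cite{Ze} proved it within a class of analytic surfaces with a single equator and simple length spectrum. Dryden--Macedo--Sena-Dias \cite{DMS} recovered single-well metrics from the equivariant spectrum. For deformations, all such hypotheses can be dropped, and so can analyticity.

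\begin{theorem}\label{thm:sphere}
Let $\mathcal I$ be a set of mutually isospectral smooth $S^1$-invariant metrics on $S^2$, connected in the $C^0$ topology. Then all members of $\mathcal I$ are isometric.
\end{theorem}

The corresponding statement for lengths of closed geodesics is false. Zoll surfaces of revolution form an infinite-dimensional family, and Abbondandolo--Mazzucchelli \cite{AM} found such families of spheres of revolution for other marked length spectra as well.

One might suspect that the K\"ahler condition alone is responsible for Theorem \ref{thm:toric}. It is not.

\begin{theorem}\label{thm:flex}
Let $F$ be a toric K\"ahler manifold of complex dimension $r\geq2$, and let $l\geq r$. There is a family of compact K\"ahler manifolds, parametrized by a torus of real dimension $2l(r-1)$, with the following properties.
\begin{enumerate}
\item Each member fibres over an abelian variety of dimension $l$, with fibres isometric to $F$.
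\item All members have the same spectrum on $(p,q)$-forms, for all $p,q$.
\item Each member is isometric to only finitely many others.
\end{enumerate}
Moreover, in every complex dimension $n\geq4$ there is a four-parameter family with properties (2) and (3) which consists of projective manifolds with K\"ahler metrics of constant scalar curvature.
\end{theorem}

We know of no earlier non-trivial continuous isospectral family of compact K\"ahler manifolds. The mechanism that gives isospectrality is not new: it is that of almost inner automorphisms, due to Gordon--Wilson \cite{GW} and DeTurck--Gordon \cite{DG}. What we add is that it can be made to act on K\"ahler metrics, and on canonical ones.

Both rigidity theorems are proved by factorization. The equivariant spectrum determines certain products, and a factor which varies continuously cannot exchange zeros with the other factors. For Theorem \ref{thm:toric} we attach finite matrices to each fixed point. We show that the equivariant spectrum determines the product of their characteristic polynomials over the fixed points. This separates fixed points whose isotropy weights agree up to sign, which the heat trace by itself only adds together. For Theorem \ref{thm:sphere} the factors are a reflection amplitude and its conjugate.

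These results fall short of spectral determination, since they do not exclude isospectral toric metrics in different connected components. We have not proved Theorem \ref{thm:toric}(2) for smooth metrics when $n\geq2$. The question in \cite{LS} of recognizing canonical toric metrics from the spectrum is not settled here either.

Section \ref{sec:back} fixes notation and reduces the rigidity problem to the equivariant spectrum. Theorem \ref{thm:toric} and its corollary are proved in Section \ref{sec:toric}, Theorem \ref{thm:sphere} in Section \ref{sec:sphere}, and Theorem \ref{thm:flex} in Section \ref{sec:flex}.

\section{Background}\label{sec:back}

\subsection{Toric K\"ahler geometry}
We refer to \cite{Ab,Gu} for the facts in this subsection. Write $T=\kt/2\pi\bZ^n$ with $\kt=\bR^n$, and let $X_a$ be the vector field generated by $a\in\kt$. The character of $T$ given by $\mu\in\bZ^n$ is written $w\mapsto w^\mu$. Our Laplacian is $\Delta=-\operatorname{div}\operatorname{grad}$.

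A \emph{toric K\"ahler structure} on $(M^{2n},T)$ is an invariant K\"ahler structure for which the action is Hamiltonian. If one exists, then $M$ is simply connected, $T$ has finitely many fixed points, and the isotropy weights at each of them form a basis of $\bZ^n$. The image of the moment map $x$ is a Delzant polytope $P$. Over its interior there are action--angle coordinates in which
\begin{equation}\label{eq:aa}
\omega=\sum dx_i\wedge d\theta_i,\qquad g=\sum G_{ij}\,dx_i\,dx_j+\sum H^{ij}\,d\theta_i\,d\theta_j .
\end{equation}
Here $G$ is the Hessian of a convex function $u$ and $H=G^{-1}$. If $y=\del u/\del x$, the functions $y_i+\bi\theta_i$ are holomorphic coordinates.

Near a fixed point $p$, averaging over $T$ gives holomorphic coordinates $z$ in which the action is diagonal. It also gives an invariant potential $K$ with $\omega=\frac{\bi}2\del\bar\del K$. The weights are independent, so the only invariant monomials are the $|z|^{2\gamma}=\prod|z_i|^{2\gamma_i}$. After rescaling the $z_i$, the Taylor series of $K$ is
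\begin{equation}\label{eq:normal}
\sum_i|z_i|^2+\sum_{d\geq2}K_d,\qquad K_d=\sum_{|\gamma|=d}k_\gamma|z|^{2\gamma}.
\end{equation}
These are the holomorphic normal coordinates in Theorem \ref{thm:toric}. If the metric is real-analytic, the series converges to $K$.

\subsection{The equivariant spectrum along a deformation}
A function $f$ has \emph{weight} $\mu$ if $w^*f=w^\mu f$ for all $w\in T$. For an invariant metric $g$, let $\lambda_{\mu,1}(g)\leq\lambda_{\mu,2}(g)\leq\cdots$ be the eigenvalues of $\Delta$ on functions of weight $\mu$. Together they form the equivariant spectrum.

\begin{lemma}\label{lem:equiv}
On a set of isospectral invariant metrics which is connected in the $C^0$ topology, the equivariant spectrum is constant.
\end{lemma}

\begin{proof}
By the min--max principle, $\lambda_{\mu,j}(g)$ is continuous in $g$. It takes values in the common spectrum, which is a discrete set.
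\end{proof}

\section{Rigidity of toric K\"ahler metrics}\label{sec:toric}

\subsection{The spectrum of a fixed point}
We use the flat trace of Atiyah and Bott \cite[\S5]{AB}. Let $w\in T$ generate a dense subgroup. Its fixed points are those of $T$, and they are non-degenerate. If $D$ is a differential operator, the Schwartz kernel of $w^*D$ can therefore be restricted to the diagonal. The result is a distributional density supported at the fixed points. Let $\tau_p(D;w)$ be its integral over a small neighbourhood of the fixed point $p$. This number does not depend on coordinates.

The flat trace is continuous on pseudodifferential operators of any fixed order, and it is the usual trace on smoothing operators. As $t\to0$, the operator $e^{-t\Delta}$ tends to the identity among operators of any positive order. Hence
\begin{equation}\label{eq:flat}
\lim_{t\to0}\Tr\big(w^*\Delta^je^{-t\Delta}\big)=\sum_p\tau_p(\Delta^j;w),\qquad j\geq0 .
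\end{equation}
The left hand side is determined by the equivariant spectrum. Up to constants, these limits are the heat coefficients of Donnelly \cite{Do}.

Choose smooth complex-valued coordinates $z_1,\dots,z_n$ centred at $p$, not necessarily holomorphic, such that $w^*z_i=w_iz_i$. Here $w_i=w^{\nu_i}$, and $\nu_1,\dots,\nu_n$ is a basis of $\bZ^n$. Consider a monomial operator $D=z^a\bar z^b\del^c\bar\del^e$. The restricted kernel is
$$(wz)^a(\overline{wz})^b\,(\del^c\bar\del^e\delta)(wz-z).$$
The substitution $v_i=(w_i-1)z_i$ shows that $\tau_p(D;w)=0$ unless $a=c$ and $b=e$. In that case
\begin{equation}\label{eq:mono}
\tau_p(z^a\bar z^b\del^a\bar\del^b;w)=\prod_{i=1}^n\frac{a_i!\,w_i^{a_i}}{(1-w_i)^{a_i+1}}\cdot\frac{b_i!\,w_i^{-b_i}}{(1-w_i^{-1})^{b_i+1}} .
\end{equation}
For a general $D$, only a finite part of the Taylor series of its coefficients contributes. So $\tau_p(D;w)$ is a rational function of $w$.

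We now interpret this function as a generating series of finite-dimensional traces. Let $E$ be the quotient of $\bC[z,\bar z,\bar z^{-1}]$ by the span of those monomials $z^\alpha\bar z^\beta$ in which some $\beta_i\geq0$. That span is stable under $z_i,\bar z_i,\del_i,\bar\del_i$, so these operators act on $E$. The module $E$ is a local cohomology module, of the kind which Kempf \cite{Ke} used to interpret fixed point formulas for characters. It is the direct sum of the spaces
$$
E_m=\operatorname{span}\{z^\alpha\bar z^\beta:\ \alpha_i\geq0,\ \beta_i<0,\ \alpha-\beta=m\},\qquad m\in\bZ^n_{>0},
$$
and $\dim E_m=m_1\cdots m_n$.

The Taylor series of an invariant differential operator $D$ consists of monomials $z^a\bar z^b\del^c\bar\del^e$ with $a-b=c-e$. They preserve $E_m$. Such a monomial vanishes on $E_m$ unless $b_i<m_i+e_i$ for all $i$, so only finitely many of them act non-trivially. Thus $E_m$ is a representation of the algebra of invariant differential operators. The matrix of $D$ on $E_m$ depends linearly on a finite jet of $D$ at $p$.

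\begin{lemma}\label{lem:local}
If $D$ is an invariant differential operator and all $|w_i|<1$, then
$$
\tau_p(D;w)=(-1)^n\sum_{m\in\bZ^n_{>0}}\tr(D|E_m)\,w_1^{m_1}\cdots w_n^{m_n}.
$$
\end{lemma}

\begin{proof}
A monomial with $(a,b)\neq(c,e)$ has no diagonal entries, so it contributes to neither side. The monomial $z^a\bar z^b\del^a\bar\del^b$ multiplies $z^\alpha\bar z^\beta$ by $\prod_i[\alpha_i]_{a_i}[\beta_i]_{b_i}$, where $[s]_k=s(s-1)\cdots(s-k+1)$. For $|\zeta|<1$ we have
$$
\sum_{s\geq0}[s]_k\,\zeta^s=\frac{k!\,\zeta^k}{(1-\zeta)^{k+1}},\qquad
\sum_{s<0}[s]_k\,\zeta^{-s}=-\frac{k!\,\zeta^{-k}}{(1-\zeta^{-1})^{k+1}} .
$$
Now compare with \eqref{eq:mono}.
\end{proof}

\begin{rem}
On the unit sphere $\Delta=-(1+|z|^2)^2\del\bar\del$. On $E_2$ it kills $\bar z^{-2}$ and sends $z\bar z^{-1}$ to $\bar z^{-2}+2z\bar z^{-1}$. Its eigenvalues on $E_2$ are therefore $0$ and $2$. These are precisely the eigenvalues of the sphere which are \emph{missing} from the spectrum of weight $2$.
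\end{rem}

\subsection{Separating the fixed points}
Choose $\xi\in\kt$ which is orthogonal to no isotropy weight. At each fixed point $p$ choose coordinates as above, independently of any metric. Replacing some of the $z_i$ by $\bar z_i$, we arrange that the weights $\nu_{p,i}$ satisfy $\langle\nu_{p,i},\xi\rangle>0$. For $\mu\in\bZ^n$, let $E_{p,\mu}$ be the space $E_m$ at $p$ if $\mu=\sum m_i\nu_{p,i}$ with all $m_i>0$, and let it be zero otherwise. For an invariant metric $g$, set
$$
\chi_{p,\mu}^g(\lambda)=\det\big(\lambda-\Delta_g|E_{p,\mu}\big).
$$

\begin{proposition}\label{prop:product}
For every $\mu$, the equivariant spectrum of $g$ determines the polynomial $\prod_p\chi^g_{p,\mu}$.
\end{proposition}

\begin{proof}
By \eqref{eq:flat}, it determines the rational function $\sum_p\tau_p(\Delta^j;w)$ on a dense subset of $T$, and hence on the complexified torus. Restrict this function to the translate of $T$ on which $|w^\nu|=e^{-\langle\nu,\xi\rangle}$ for all $\nu$. There Lemma \ref{lem:local} applies at all the fixed points at once. It shows that the coefficient of $w^\mu$ is
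$$(-1)^n\sum_p\tr(\Delta^j|E_{p,\mu}).$$
The sign is the same for all $p$. So we know all the power sums of the eigenvalues of $\Delta$ on the finite-dimensional space $\bigoplus_pE_{p,\mu}$. They determine its characteristic polynomial.
\end{proof}

\begin{corollary}\label{cor:sep}
In the situation of Theorem \ref{thm:toric}, the function $\tau_p(\Delta_g^j;w)$ is independent of $(g,J)\in\mathcal I$, for each fixed point $p$ and each $j$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:equiv} and Proposition \ref{prop:product}, $\chi^g_{p,\mu}$ is a monic divisor of a polynomial which does not depend on $g$. There are only finitely many such divisors. Since $\chi^g_{p,\mu}$ depends continuously on $g$, it is constant on $\mathcal I$. Hence so is $\tr(\Delta_g^j|E_{p,\mu})$, and Lemma \ref{lem:local} gives the claim.
\end{proof}

\subsection{Recovering the K\"ahler potential}

\begin{proposition}\label{prop:jet}
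In holomorphic normal coordinates at $p$, the rational functions $\tau_p(\Delta^j;w)$ of $w_1,\dots,w_n$, for $j\geq1$, determine all the coefficients $k_\gamma$ in \eqref{eq:normal}.
\end{proposition}

\begin{proof}
Give $z_i,\bar z_i$ degree $\frac12$ and $\del_i,\bar\del_i$ degree $-\frac12$. The operator $-\frac14\Delta=\sum g^{i\bar j}\del_i\bar\del_j$ has the Taylor expansion
$$
\square+B_0+B_1+\cdots,\qquad \square=\sum_i\del_i\bar\del_i ,
$$
where $\square$ has degree $-1$ and $B_l$ has degree $l$. Inverting the matrix $(\del_i\bar\del_jK)$ shows that $B_{d-2}$ equals $-\sum_{|\gamma|=d}k_\gamma D_\gamma$ plus terms which depend only on $K_2,\dots,K_{d-1}$. Here
$$
D_\gamma=\sum_{i,j}\gamma_i\gamma_j\,z^{\gamma-e_j}\bar z^{\gamma-e_i}\del_i\bar\del_j ,
$$
and $e_1,\dots,e_n$ is the standard basis.

Suppose that two potentials give the same functions $\tau_p(\Delta^j;w)$ and that they agree in degrees below $d$, where $d\geq2$. Let $\kappa_\gamma$, for $|\gamma|=d$, be the differences of their coefficients. We show that all $\kappa_\gamma$ vanish, and the proposition then follows by induction.

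Only the degree zero part of $\Delta^{d-1}$ contributes to $\tau_p$. Consider a product of $d-1$ of the operators $\square,B_0,B_1,\dots$ of total degree zero. It involves $K_d$ or higher terms only if one factor is $B_{d-2}$ and all the others are $\square$. By Lemma \ref{lem:local}, $\tau_p$ is invariant under cyclic permutation of the factors. Therefore
\begin{equation}\label{eq:linear}
\sum_{|\gamma|=d}\kappa_\gamma\,\tau_p(D_\gamma\square^{d-2};w)=0 .
\end{equation}

Expand $\square^{d-2}=\sum_{|\sigma|=d-2}\frac{(d-2)!}{\sigma!}\del^\sigma\bar\del^\sigma$. The $(i,j)$ term of $D_\gamma$ contributes to $\tau_p$ only together with $\sigma=\gamma-e_i-e_j$. For this $\sigma$ we have $\gamma!/\sigma!=\gamma_i(\gamma_j-\delta_{ij})$, and the right hand side vanishes if $\sigma$ has a negative entry. So \eqref{eq:mono} gives, for $w\in T$,
$$
\tau_p(D_\gamma\square^{d-2};w)=\frac{(d-2)!\,\gamma!}{\prod_k|1-w_k|^{2\gamma_k+2}}\sum_{i,j}\gamma_i(\gamma_j-\delta_{ij})(w_i-1)(\bar w_j-1).
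$$
Put $w_k=e^{\bi s\theta_k}$ in \eqref{eq:linear} and take the leading term as $s\to0$. We obtain the identity of Laurent polynomials
$$
\sum_{|\gamma|=d}\kappa_\gamma\,\gamma!\;\theta^{-2\gamma}\sum_{i,j}\gamma_i(\gamma_j-\delta_{ij})\,\theta_i\theta_j=0 .
$$
For $i\neq j$, the part which is odd in both $\theta_i$ and $\theta_j$ gives $\kappa_\gamma\gamma_i\gamma_j=0$ for every $\gamma$. This leaves only the indices $\gamma=de_i$. They contribute multiples of the monomials $\theta_i^{2-2d}$, with coefficients $d!\,d(d-1)\kappa_{de_i}$. These monomials are distinct, so the remaining $\kappa_\gamma$ vanish too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
The weights of $T$ on $(T_pM,J)$ are integral and vary continuously with $J$, so they are constant on $\mathcal I$. Part (1) now follows from Corollary \ref{cor:sep} and Proposition \ref{prop:jet}.

For two analytic members, identifying their normal coordinates at $p$ gives a local isometry which is holomorphic and equivariant. A local isometry between complete, simply connected, real-analytic Riemannian manifolds extends to a global isometry \cite[Ch.~VI, \S6]{KN}. The extension is holomorphic because both complex structures are parallel. It is equivariant because a Killing field is determined by its restriction to an open set. It therefore matches the two moment maps up to a constant.
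\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The Dirichlet form and the volume density of $g_s$ extend holomorphically to a complex neighbourhood of $s_0$. So does $(\Delta_s+1)^{-1}$, as a bounded operator from $L^2$ to $H^1$. The inclusion $H^1\subset L^2$ lies in the Schatten classes of exponent greater than $2n$. Hence the functions $\Tr(\Delta_s+1)^{-j}$, for $j>2n$, are holomorphic on one common neighbourhood of $s_0$.

For real $s$ these functions determine the spectrum. So the parameters $s$ for which $g_s$ is isospectral to $g_{s_0}$ form a real-analytic set near $s_0$. Such a set is locally connected, and Theorem \ref{thm:toric} applies to the component of $s_0$.

The Guillemin metrics of polytopes with given normals and combinatorial type are K\"ahler quotients of one complex vector space at varying levels \cite{Gu}. They live on a fixed toric variety. By the analytic implicit function theorem they are jointly analytic in the point and the level.
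\end{proof}

\section{Smooth metrics on the sphere}\label{sec:sphere}

The proof of Theorem \ref{thm:sphere} uses two classical ideas. One is Regge's complex angular momentum \cite{Re}; see \cite{DKN} for its use in geometric inverse problems. The other comes from phase retrieval \cite{Wa}: the modulus of an entire function on the real line determines its zeros up to complex conjugation.

\subsection{Transmission and reflection}
Away from the poles, a smooth $S^1$-invariant metric on $S^2$ has the form
$$
g=f(y)(dy^2+d\theta^2),\qquad y\in\bR,
$$
where $f>0$ and $f(y)\sim C_\pm e^{\mp2y}$ as $y\to\pm\infty$, with $C_\pm>0$. We fix an orientation and require $y=0$ on a given orbit.

The function $f$ is the squared length of the rotation field, and $dy$ is determined pointwise by the metric. So if $g_i\to g$ uniformly, then $f_i\to f$ pointwise. The integrals $\int f_i$ also converge, since they are the areas divided by $2\pi$. Hence $f\in L^1(\bR)$ depends continuously on $g$.

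The eigenvalue equation in weight $m$ is
\begin{equation}\label{eq:ode}
-\psi''+m^2\psi=\lambda f\psi .
\end{equation}
We study it for $\lambda\in\bC$ and $\operatorname{Re}m\geq0$, $m\neq0$. Let $\psi=e^{my}\phi$ be the solution defined by
\begin{equation}\label{eq:volt}
\phi(y)=1-\lambda\int_{-\infty}^y\frac{1-e^{-2m(y-s)}}{2m}f(s)\phi(s)\,ds .
\end{equation}
Set
$$
a(m,\lambda)=1-\frac{\lambda}{2m}\int_\bR f\phi\,ds,\qquad
b(m,\lambda)=\frac{\lambda}{2m}\int_\bR e^{2ms}f\phi\,ds,
$$
where $b$ is used only for imaginary $m$. For $m=\bi k$ with $k$ real, we have $\psi=ae^{\bi ky}+be^{-\bi ky}+o(1)$ as $y\to+\infty$.

The kernel in \eqref{eq:volt} is bounded by $1/|m|$, and iteration gives $|\phi|\leq\exp(|\lambda|\,\|f\|_{L^1}/|m|)$. It follows that $a$ and $b$ are entire in $\lambda$. They are continuous in $(f,m)$, locally uniformly in $\lambda$. Moreover $a$ is holomorphic in $m$ for $\operatorname{Re}m>0$, and for each $\lambda$ it is bounded on $\operatorname{Re}m\geq1$.

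\begin{lemma}\label{lem:order}
As functions of $\lambda$, both $a$ and $b$ have order at most $1/2$.
\end{lemma}

\begin{proof}
The kernel in \eqref{eq:volt} is also bounded by $y-s$. So for $j\geq1$ the coefficient of $\lambda^j$ in $a$ or $b$ has modulus at most
$$
\frac1{2|m|}\int_{s_1<\dots<s_j}\prod_{i=1}^jf(s_i)\prod_{i=1}^{j-1}(s_{i+1}-s_i)\,ds .
$$
Let $\sigma:\bR\to(0,4)$ satisfy $\sigma'(s)=e^{-|s|/2}$. For $s<t$ we have $t-s\leq e^{(|s|+|t|)/2}(\sigma(t)-\sigma(s))$. Also $f(s)e^{|s|}\leq C\sigma'(s)$ for some $C$. In the variables $\sigma(s_i)$, the integral is therefore at most $C^j4^{2j-1}/(2j-1)!$.
\end{proof}

\begin{lemma}\label{lem:a}
The equivariant spectrum determines the function $a$.
\end{lemma}

\begin{proof}
Let $m$ be a positive integer. Up to a non-zero constant, $a(m,\lambda)$ is the Wronskian of $\psi$ with the solution $\psi_+$ asymptotic to $e^{-my}$ at $+\infty$. So it vanishes exactly when $\psi$ is bounded, that is, when $\psi e^{\bi m\theta}$ extends to an eigenfunction on $S^2$. At such a $\lambda$, which is real, the derivative of the Wronskian is $\pm\int f\psi\psi_+\neq0$. Hence the zeros are simple. Since $a(m,0)=1$, Lemma \ref{lem:order} and Hadamard's theorem give
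$$a(m,\lambda)=\prod_j\big(1-\lambda/\lambda_{m,j}\big).$$

A bounded holomorphic function on $\operatorname{Re}m>1$ which vanishes at the integers is zero, by the Blaschke condition. So $a$ is determined for $\operatorname{Re}m>0$, and then by continuity for imaginary $m\neq0$.
\end{proof}

For real $\lambda$ and $m=\bi k$, the quantity $\operatorname{Im}(\bar\psi\psi')$ is independent of $y$. Comparing its values at the two ends gives $|a|^2-|b|^2=1$. With the notation $h^*(\lambda)=\overline{h(\bar\lambda)}$, we obtain an identity of entire functions of $\lambda$:
\begin{equation}\label{eq:unit}
b\,b^*=a\,a^*-1\qquad(m=\bi k).
\end{equation}

\subsection{Fixing the phase}

\begin{lemma}\label{lem:barrier}
For each real $k\neq0$ there is a number $\rho(k)\neq0$, independent of the metric, such that
$$
\lim_{\kappa\to+\infty}(\kappa^2C_+)^{-\bi k}\,\frac{b(\bi k,-\kappa^2)}{a(\bi k,-\kappa^2)}=\rho(k).
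$$
\end{lemma}

\begin{proof}
The equation is now $\psi''=(\kappa^2f-k^2)\psi$. Put $\ell_\pm=\frac12\log(\kappa^2C_\pm)$.

As $\kappa\to\infty$, the function $\kappa^2f(s-\ell_-)$ tends to $e^{2s}$ in $L^1$ on every left half-line. By \eqref{eq:volt}, $e^{\bi k\ell_-}\psi(s-\ell_-)$ converges locally in $C^1$ to a non-zero multiple of the Bessel function $I_{\bi k}(e^s)$. The modulus of this limit has positive derivative for large $s$. Moreover $f\geq ce^{-2|y|}$ for some $c>0$. We can therefore fix $R$ such that, for all large $\kappa$,
$$
(|\psi|^2)'(R-\ell_-)>0,\qquad \kappa^2f\geq k^2\quad\text{on }[R-\ell_-,\ell_+-R].
$$
Since $(|\psi|^2)''=2|\psi'|^2+2(\kappa^2f-k^2)|\psi|^2$, the modulus $|\psi|$ increases on this whole interval.

Let $\rho_\kappa$ be the expression whose limit we seek. By \eqref{eq:unit}, $|\rho_\kappa|<1$. The function $U_\kappa(s)=a^{-1}e^{-\bi k\ell_+}\psi(s+\ell_+)$ is asymptotic to $e^{\bi ks}+\rho_\kappa e^{-\bi ks}$ at $+\infty$. Also $\kappa^2f(s+\ell_+)$ tends to $e^{-2s}$ in $L^1$ on every right half-line.

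Take any sequence along which $\rho_\kappa$ converges, to $\rho$ say. Then $U_\kappa$ converges locally uniformly to the solution $U$ of $U''=(e^{-2s}-k^2)U$ which is asymptotic to $e^{\bi ks}+\rho e^{-\bi ks}$. By the previous paragraph, $|U|$ is non-decreasing on $(-\infty,-R]$, hence bounded there. So $U$ is a multiple of the Bessel function $K_{\bi k}(e^{-s})$. This determines $\rho$ in terms of $k$ alone. That Bessel function is real, so $|\rho|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Fix $g_0\in\mathcal I$, and mark its data with the index $0$. By Lemmas \ref{lem:equiv} and \ref{lem:a}, the function $a$ is the same for all $g\in\mathcal I$. Fix a real $k\neq0$. By \eqref{eq:unit}, the entire function $bb^*$ is also the same for all $g\in\mathcal I$. It is not identically zero, by Lemma \ref{lem:barrier}. So the zeros of $b(\bi k,\cdot)$ lie in a fixed discrete set.

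By Hurwitz's theorem, the order of vanishing of $b(\bi k,\cdot)$ at each point of this set is a locally constant function of $g$. It is therefore constant on $\mathcal I$. Lemma \ref{lem:order} and Hadamard's theorem now give $b(\bi k,\lambda)=c(k)\,b_0(\bi k,\lambda)$, with $c(k)$ independent of $\lambda$. Lemma \ref{lem:barrier} identifies this factor:
$$
c(k)=e^{2\bi kh},\qquad h=\tfrac12\log(C_+/C_{+,0}).
$$
Finally, differentiate at $\lambda=0$, where $\phi=1$. We get
$$
\int_\bR e^{2\bi ks}f(s)\,ds=e^{2\bi kh}\int_\bR e^{2\bi ks}f_0(s)\,ds\qquad\text{for all }k\neq0 .
$$
Hence $f(y)=f_0(y-h)$, and $g$ is isometric to $g_0$.
\end{proof}

\section{Isospectral deformations of K\"ahler metrics}\label{sec:flex}

\subsection{The construction}
In this section $T$ has dimension $r$ and acts on the toric K\"ahler manifold $F$, with moment map $x:F\to P$. The metrics we use are a variant of the generalized Calabi construction \cite{ACGT}.

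Let $V=\bC^l$, with coordinates $z=p+\bi q$, and let $\Lambda=\bZ[\bi]^l$. Choose symmetric integer $l\times l$ matrices $S_1,\dots,S_r$ such that
\begin{equation}\label{eq:N}
S(\mu):=\textstyle\sum_i\mu_iS_i\ \text{ is invertible for every }\mu\in\bZ^r\setminus\{0\}.
\end{equation}
They exist whenever $l\geq r$. Indeed, let $\epsilon_a=2^{(a-1)/l}$, and let $(S_i)_{ab}$ be the trace of $\epsilon_i\epsilon_a\epsilon_b$ from $\bQ(2^{1/l})$ to $\bQ$. Then \eqref{eq:N} is the non-degeneracy of the trace form.

Define a constant $\kt$-valued form $\Omega$ of type $(1,1)$ on $V$, and a primitive $\eta$ of it, by
$$
\Omega_i=4\pi\sum_{a,b}(S_i)_{ab}\,dp_a\wedge dq_b,\qquad \eta_z=\tfrac12\Omega(z,\cdot).
$$
Choose $c$ so large that $cI+S(x)$ is positive definite for $x\in P$. Let $\omega_x=4\pi\sum(cI+S(x))_{ab}\,dp_a\wedge dq_b$.

On $V\times F$, call $\tilde v=v-X_{\eta(v)}$ the horizontal lift of $v\in V$. Declare the horizontal spaces to be orthogonal to the fibres. Give them the Hermitian structure of $(V,\omega_x)$, and give the fibres that of $F$. In the coordinates \eqref{eq:aa}, the fundamental form is
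$$\omega=\omega_x+\sum_i dx_i\wedge(d\theta_i+\eta_i),$$
which is closed. The $(1,0)$-forms are spanned by the $dz_a$ and the forms $\vartheta_i=dy_i+\bi(d\theta_i+\eta_i)$. Since $d\vartheta_i=\bi\Omega_i$ has type $(1,1)$, the structure is integrable. It is therefore K\"ahler.

The torus $T$ acts by holomorphic isometries. So do the maps
$$
\phi_v(z,o)=\big(z+v,\ \exp(-\tfrac12\Omega(v,z))\cdot o\big),\qquad v\in V .
$$
They commute with $T$ and satisfy
\begin{equation}\label{eq:heis}
\phi_v\phi_{v'}=\exp(-\tfrac12\Omega(v,v'))\,\phi_{v+v'},\qquad
\phi_v\phi_{v'}\phi_v^{-1}=\exp(-\Omega(v,v'))\,\phi_{v'} .
\end{equation}
Because $\Omega(\Lambda,\Lambda)\subset4\pi\bZ^r$, the map $\gamma\mapsto\phi_\gamma$ is a homomorphism on $\Lambda$. For $\chi\in\Hom_\bR(V,\kt)$, define
$$
\Gamma_\chi=\{\exp(\chi(\gamma))\,\phi_\gamma:\gamma\in\Lambda\},\qquad M_\chi=\Gamma_\chi\backslash(V\times F).
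$$
This is a compact K\"ahler manifold fibred over $V/\Lambda$. The map $(z,o)\mapsto(z,\exp(\chi(z))o)$ conjugates $\Gamma_0$ to $\Gamma_\chi$. So we may regard the $M_\chi$ as a smooth family of invariant K\"ahler structures on $M_0$.

The manifold $M_\chi$ depends only on the element $\exp\chi$ of $\Hom(\Lambda,T)$. By \eqref{eq:heis}, $\phi_v$ induces an isometry from $M_\chi$ to $M_{\chi-\Omega(v,\cdot)}$. The elements $\exp\Omega(v,\cdot)$ form a closed subtorus of dimension $2l$, since they are the image of $V/\Lambda$ under a homomorphism with finite kernel. Our parameter space is the quotient
$$
\mathcal T=\Hom(\Lambda,T)\big/\{\exp\Omega(v,\cdot):v\in V\},\qquad \dim\mathcal T=2l(r-1).
$$

\begin{proposition}\label{prop:iso}
All the $M_\chi$ have the same spectrum on $(p,q)$-forms, for all $p$ and $q$.
\end{proposition}

\begin{proof}
Each eigenspace splits according to the weights of $T$. The forms of weight $\mu$ on $M_\chi$ are the forms $\alpha$ of weight $\mu$ on $V\times F$ such that
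$$\phi_\gamma^*\alpha=e^{-\bi\langle\mu,\chi(\gamma)\rangle}\alpha\qquad\text{for all }\gamma\in\Lambda.$$
For $\mu=0$ this condition does not involve $\chi$. For $\mu\neq0$, condition \eqref{eq:N} provides $v\in V$ with $\langle\mu,\Omega(v,\cdot)\rangle=\langle\mu,\chi\rangle$. By \eqref{eq:heis}, $\phi_v^*$ maps the forms of weight $\mu$ on $M_0$ bijectively to those on $M_\chi$. It preserves types and commutes with the Laplacian.
\end{proof}

\begin{proposition}\label{prop:noniso}
Each isometry class contains $M_\chi$ for only finitely many classes $[\chi]\in\mathcal T$.
\end{proposition}

\begin{proof}
The fibre is simply connected, so $\pi_1(M_\chi)=\Lambda$. The harmonic $1$-forms are thus spanned by the $dp_a$ and $dq_a$. It follows that an isometry $M_\chi\to M_{\chi'}$ covers an affine map of $V/\Lambda$. Its linear part preserves both $\Lambda$ and the $L^2$ product on harmonic $1$-forms, which does not depend on $\chi$. So the linear part lies in a fixed finite group. It is therefore enough to show that $[\chi]=[\chi']$ whenever an isometry $\Phi:M_\chi\to M_{\chi'}$ covers a translation. After composing with some $\phi_v$, we may assume that $\Phi$ covers the identity.

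Then $\Phi$ preserves the fibres and their orthogonal complements, hence every field $\tilde v$. It therefore preserves the brackets $[\tilde v,\tilde v']=-X_{\Omega(v,v')}$. By \eqref{eq:N}, the $S_i$ are linearly independent, so the values of $\Omega$ span $\kt$. Thus $\Phi$ commutes with $T$.

For $\gamma\in\Lambda$, the curves $s\mapsto(s\gamma,o)$ are horizontal. So the time-one flow of $\tilde\gamma$ acts on the fibre of $M_\chi$ over $0$ as $\exp(-\chi(\gamma))$. The map $\Phi$ intertwines these flows and commutes with $T$, which acts effectively. Hence $\exp\chi=\exp\chi'$ on $\Lambda$.
\end{proof}

This proves parts (1)--(3) of Theorem \ref{thm:flex}.

\subsection{Constant scalar curvature}
Let $\varrho(x)=\det(I+c^{-1}S(x))$. The form $\bigwedge_adz_a\wedge\bigwedge_i\vartheta_i$ is closed, so it is a holomorphic volume form on the open set where $T$ acts freely. Relative to it, the volume density of $\omega$ is a constant multiple of $\varrho\det H$. The scalar curvature of $M_\chi$ is therefore $\Delta\log(\varrho\det H)$.

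On functions of $x$, the Laplacian is $-\varrho^{-1}\sum\del_i(\varrho H^{ij}\del_j)$. Since $G$ is a Hessian, we also have $\sum_jH^{ij}\del_j\log\det H=\sum_j\del_jH^{ij}$. Hence
\begin{equation}\label{eq:scal}
\begin{split}
\scal&=-\frac1\varrho\sum_{i,j}\del_i\del_j(\varrho H^{ij})\\
&=\scal_F+\frac2\varrho\sum_i(\del_i\varrho)\,\Delta_Fx_i-\frac1\varrho\sum_{i,j}(\del_i\del_j\varrho)\,g_F(X_i,X_j),
\end{split}
\end{equation}
where $X_1,\dots,X_r$ are the generators of the action.

\begin{proof}[End of the proof of Theorem \ref{thm:flex}]
Take $l=r=2$, $F=\bcp^1\times\bcp^1$ and $P=[-1,1]^2$. Let
$$
S(x)=\begin{pmatrix}x_1&x_2\\x_2&-x_1\end{pmatrix}.
$$
Condition \eqref{eq:N} holds, and $\varrho=1-\varepsilon|x|^2$ with $\varepsilon=c^{-2}$. We choose the metric on $F$ by the implicit function theorem, as in LeBrun--Simanca \cite{LeS}.

Let $\omega_F$ be the product of round metrics. Let $\iota$ be the holomorphic involution which inverts the affine coordinate in each factor. Consider the metrics $\omega_F+\bi\del\bar\del\varphi$, where $\varphi\in C^{4,\alpha}(F)$ is small, has mean zero, and is invariant under $T$ and $\iota$. Normalize their moment maps to be odd under $\iota$. These moment maps are affine in $d\varphi$ and have image $P$.

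The last expression in \eqref{eq:scal} defines a smooth map $\mathcal S(\varepsilon,\varphi)$ with values in $C^{0,\alpha}(F)$. Its values are invariant under $T$, and under $\iota$ because $\varrho$ is even. At $(0,0)$ the value is constant, and the derivative in $\varphi$ is a non-zero multiple of the Lichnerowicz operator. This operator is elliptic and self-adjoint, and its kernel consists of the Killing potentials. The $T$-invariant Killing potentials are the affine functions of $x$. Among these, only the constants are invariant under $\iota$.

So the equation $\mathcal S(\varepsilon,\varphi)=\text{constant}$ has a solution for all small $\varepsilon>0$. The solution is smooth by elliptic regularity. With this metric on $F$, every $M_\chi$ has constant scalar curvature. It is a fibre product of two projectivized rank two bundles over the abelian surface $V/\Lambda$, so it is projective. Here $\dim\mathcal T=4$.

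For $n>4$, take the product with a round $(\bcp^1)^{n-4}$. The spectra remain equal. The proof of Proposition \ref{prop:noniso} is unchanged, because it uses only that the fibre is simply connected and that $T$ acts effectively on it.
\end{proof}

\end{document}
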